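\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Mach}{\mathcal{M}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\TA}{\mathfrak{A}}
\newcommand{\TB}{\mathfrak{B}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{From Stack Machines to Euclidean Stable Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Seen from far away, the universal cover of a Riemannian torus looks like a normed space, whose norm is called the stable norm. A flat torus has Euclidean stable norm, and Bangert proved the converse in dimension two. This paper addresses the question of whether the converse persists in higher dimensions. It is shown to fail for \(C^\infty\) metrics in every dimension \(n\geq5\). More generally, on any closed connected orientable manifold of dimension at least five, whatever its first Betti number, every Euclidean norm on first homology is the stable norm of a smooth metric. The metrics are built from finitely many tubes whose holonomy is a reversible machine with four stacks, arranged so that no curve can profit by falsifying the memory of the machine. Dimensions three and four remain undecided.
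\end{abstract}

\begin{quotation}\noindent
\textsc{flat torus}; \textsc{Hedlund metric}; \textsc{minimal geodesic}; \textsc{pseudo-orbit}; \textsc{reversible computation}; \textsc{rigidity}; \textsc{stable norm}; \textsc{stack machine}
\end{quotation}

\section{Introduction}\label{sec:intro}

How much of a Riemannian torus can be recovered from its large-scale geometry? The question has lately received fresh attention (Marques, Neves and Sun, 2026; Nguyen, 2026). The basic large-scale invariant is the following.

\begin{defn}[Stable norm; Federer, 1974]
Let \((M,g)\) be a closed connected Riemannian manifold, and let \(\Gamma\) be the image of \(H_1(M;\Z)\) in \(V=H_1(M;\R)\). The \emph{stable norm} is the norm on \(V\) for which
\[
\|a\|_g=\inf\{\len_g(\gamma)/r\;:\;r\in\mathbb{N},\ \gamma\text{ a closed curve in the class }ra\},\qquad a\in\Gamma .
\]
A norm is called \emph{Euclidean} if it arises from an inner product.
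\end{defn}

In the universal cover of a torus, distance agrees with the stable norm up to a bounded error (Burago, 1992). Flat tori have Euclidean stable norm. \emph{Must a torus with Euclidean stable norm be flat?} Bangert (1994) proved that it must in dimension two. In any dimension, Burago and Ivanov (1995) obtain flatness if the volume also agrees with that of the corresponding flat torus. Marques, Neves and Sun (2026) obtain flatness for metrics which are close to that flat metric in the smooth topology, and record as an open problem whether closeness can be dispensed with. For the stable norm in codimension one they, and also Nguyen (2026), give non-flat examples on the three-torus. In degree one, the tubes of Hedlund (1932) allow polyhedral stable norms to be prescribed (Bangert, 1990; Babenko and Balacheff, 2006), while Burago, Ivanov and Kleiner (1997) show that smoothness of the metric does restrict the norm.

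We show that the answer is no for smooth metrics in every dimension \(n\geq5\). In fact \emph{every Euclidean norm on the first homology of a closed connected orientable manifold of dimension at least five is the stable norm of a \(C^\infty\) metric}.

To pass from a polytope to a round ball, the lengths of curves in Hedlund's tubes must be corrected at infinitely many scales. The correction at length scale \(T\) is worth about \(1/T\), and to administer it we use a clock with \(T\) states, recorded in the transverse position of a curve within the tubes. The obstacle is that a curve can move sideways by \(r\) at a cost of order only \(r^2\). So the states of the clock must be kept much more than \(T^{-1/2}\) apart, even while a smooth mechanism stretches them in order to read them. We reserve one transverse direction at a time for stretching, and spread the clock over three others, where its states are about \(T^{-1/3}\) apart. Together with the direction of travel, this accounts for five dimensions.

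Several ideas are borrowed. Burago and Ivanov (2015) produce a round norm from a non-periodic graph by averaging two-way choices with equidistributed prices, and Lemma~\ref{lem:refund} is a finite form of that device. The representation of machines by piecewise affine maps is due to Moore (1991); see Cardona, Miranda, Peralta-Salas and Presas (2021) for its use in smooth flows. Hierarchies of machines, each simulating the next, come from G\'acs (1986), and our use of the recursion theorem follows Durand, Romashchenko and Shen (2012). Keeping the fast digits of a counter permanently near the head is the theme of Seiferas and Vit\'anyi (1988).

The argument is laid out in the following way. The remainder of this introduction fixes notation (Subsection~\ref{sec:notation}) and recalls two facts about computation (Subsection~\ref{sec:machines}). Section~\ref{sec:refunds} describes the corrections, which take the form of refunds of energy computed from parities (Lemma~\ref{lem:refund}). Section~\ref{sec:cascade} introduces an infinite cascade of finite cells which check claims for these refunds, and Section~\ref{sec:stacks} runs the whole cascade on a single finite machine (Lemma~\ref{lem:program}). Section~\ref{sec:errors} attaches smooth tolls to the machine. It shows that some error-free runs pay just the Euclidean price (Theorem~\ref{thm:upper}), and that a run with errors can save no more than a constant plus a multiple of its total squared error (Theorem~\ref{thm:lower}). Section~\ref{sec:metric} converts machine and tolls into a metric (Theorem~\ref{thm:main}, Corollary~\ref{cor:tori}). Section~\ref{sec:conclusion} lists what is left open.

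\subsection{Notation and basic results for Euclidean norms}\label{sec:notation}

Throughout, \(M\) is a closed connected oriented smooth manifold of dimension \(n\geq5\) with \(V\neq0\), and \(|\cdot|\) is a Euclidean norm on \(V\). Paths are piecewise smooth. Fix a closed \(V\)-valued \(1\)-form \(\Theta\) whose integral over each closed curve is the class of that curve, and call \(\Delta(\gamma)=\int_\gamma\Theta\) the \emph{displacement} of a path \(\gamma\).

The convex cone generated by the quadratic forms \(\langle m,\cdot\rangle^2\), for \(m\in\Gamma\), is dense in the cone of positive semidefinite forms, and so contains its interior. Hence there are \(m_1,\ldots,m_N\in\Gamma\) and \(c_1,\ldots,c_N>0\) with \(|q|^2=\sum_\nu c_\nu\langle m_\nu,q\rangle^2\) for all \(q\in V\). For \(S\in\R^N\) and \(T>0\) put
\[
\pi S=\sum_\nu S_\nu m_\nu,\qquad Q(S)=\sum_\nu\frac{S_\nu^2}{c_\nu},\qquad E(S,T)=\frac{Q(S)}{2T}+\frac T2 .
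\]
We think of \(E(S,T)\) as the \emph{energy} needed to make the move \(S\) in time \(T\).

\begin{lem}\label{lem:energy}
Always \(E(S,T)\geq|\pi S|\). Each unit vector \(v\in V\) equals \(\pi\xi\) for some \(\xi\) with \(Q(\xi)=1\).
\end{lem}
\begin{proof}
The Cauchy--Schwarz inequality gives \(\langle\pi S,q\rangle\leq Q(S)^{1/2}|q|\), and \(Q(S)^{1/2}\leq E(S,T)\). For the second assertion take \(\xi_\nu=c_\nu\langle m_\nu,v\rangle\).
\end{proof}

Fix an integer \(C_0\geq1+\max_\nu\sqrt{c_\nu}\). The \emph{parity} \(\overline S\in\{0,1\}^N\) of \(S\in\Z^N\) is its reduction modulo \(2\). Parities, and strings of bits generally, are added modulo \(2\). For \(G\in\Z^N\), let \(G[\sigma]\) be the element of \(G+\{0,1\}^N\) with parity \(\sigma\).

\subsection{Reversible stack machines}\label{sec:machines}

A \emph{symbol} is an element of \(\{0,\ldots,2^{16}-1\}\), or equivalently a string of \(16\) bits.

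\begin{defn}\label{def:machine}
A \emph{reversible stack machine} has four stacks of symbols, finitely many states, and finitely many \emph{transitions} between states. Each transition either leaves the stacks alone, or pushes a specified symbol onto a specified stack, or pops a specified symbol from a specified stack. Moreover:
\begin{enumerate}
\item distinct transitions leaving the same state pop distinct symbols from the same stack;
\item distinct transitions entering the same state push distinct symbols onto the same stack.
\end{enumerate}
\end{defn}

Our operations will be partial injections. To \emph{require} a condition is to leave the operation undefined when the condition is false; in that event we say that the operation \emph{fails}.

We use two standard facts about one-tape Turing machines. A \emph{gate} means a \textsc{not}, controlled-\textsc{not} or Toffoli gate.
\begin{itemize}
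\item[(F1)] (Bennett, 1973, applied to the tableau circuit of Sipser, 2013, \S9.3.) Fix a Turing machine \(\TA\). Given \(\tau\), and lengths at most \(\tau\) for input \(x\) and output \(y\), there is a circuit with \(O(\tau^2)\) gates and auxiliary bits which maps \((x,y,0)\) to \((x,y+\TA(x),0)\) whenever \(\TA\) halts on \(x\) within \(\tau\) steps. The circuit writes out the tableau of the computation, copies the answer, and erases the tableau in reverse order. It is therefore generated by a bounded number of nested loops around fixed blocks of gates.
\item[(F2)] (Kleene's recursion theorem; Sipser, 2013, \S6.1.) For every Turing machine \(\TB\) there is a Turing machine \(\TA\) which writes its own description next to its input and then runs \(\TB\).
\end{itemize}

\section{Energy and refunds}\label{sec:refunds}

A sequence of moves has at least as much energy as the single move with the same total and duration. The surplus can be estimated, sharply, using only parities and a counter. Write \(i_u\) for the binary digits of an integer \(i=\sum_u2^ui_u\).

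\begin{defn}
The \emph{fair splitting} of \(S\in\Z^N\) into \(K\) parts is the sequence \(S_0,\ldots,S_{K-1}\) in \(\Z^N\), with sum \(S\), such that in each coordinate the entries differ by at most \(1\) and the odd entries come first.
\end{defn}

\begin{lem}\label{lem:refund}
Let \(K=2^\ell\). For any \(S_0,\ldots,S_{K-1}\in\Z^N\) with sum \(S\),
\[
\sum_{i<K}E(S_i,T)-E(S,KT)\;\geq\;\sum_{i<K}\sum_{u<\ell}(-1)^{i_u}\,2^u\,\frac{Q(\overline{S_i})}{2KT},
\]
with equality for the fair splitting.
\end{lem}
\begin{proof}
The left side is \((2KT)^{-1}\sum_{i<i'}Q(S_i-S_{i'})\). Since \(\sum_u(-1)^{i_u}2^u=K-1-2i\), the right side is \((2KT)^{-1}\sum_{i<i'}\bigl(Q(\overline{S_i})-Q(\overline{S_{i'}})\bigr)\). Now compare coordinate by coordinate. Integers \(s,s'\) satisfy \((s-s')^2\geq\overline s-\overline{s'}\), with equality if \(s=s'\) or if \(|s-s'|=1\) and \(s\) is odd.
\end{proof}

We apply this at a sequence of scales depending on two integers. The first, \(A\geq2\), is fixed in Lemma~\ref{lem:program}; the second, \(h\), is then taken sufficiently large. Put
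\[
T_k=2^{k^{2A}},\qquad K_k=T_k/T_{k-1}=2^{\ell_k},\qquad p=2^{h-1},\qquad P_h=1,\quad P_{j+1}=2^jP_j .
\]
Then \(pP_j\leq2^{j^2/2}\). Hence, as \(k\to\infty\) and uniformly in \(h\leq k\),
\begin{equation}\label{eq:small}
K_k,\ \ell_k\text{ and }pP_k\text{ are all }T_k^{o(1)} .
\end{equation}
For large \(h\) we also have
\begin{equation}\label{eq:room}
\ell_kP_{k^A}\leq\ell_kT_k^{1/2}\leq T_{k-1}\qquad(k\geq h).
\end{equation}
A \emph{\(k\)-interval} is an interval \([rT_k,(r+1)T_k)\) with \(r\in\Z\). Its \emph{children} are the \(K_k\) consecutive \((k-1)\)-intervals which it contains.

\begin{lem}\label{lem:plan}
Let \(\xi\in\R^N\), and let \(G_k=\lfloor T_k\xi\rfloor\) coordinatewise. One can assign a vector \(S(I)\in G_k+\{0,1\}^N\) to each \(k\)-interval \(I\), for all \(k\geq h-1\), so that for \(k\geq h\) the children of \(I\) carry the fair splitting of \(S(I)\).
\end{lem}
\begin{proof}
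In each coordinate \(K_kG_{k-1}\leq G_k<K_k(G_{k-1}+1)\). So the fair splitting of an element of \(G_k+\{0,1\}^N\) has its parts in \(G_{k-1}+\{0,1\}^N\). Assign \(G_R\) to every \(R\)-interval, split repeatedly, and take a subsequential limit as \(R\to\infty\).
\end{proof}

\section{A cascade of verifiers}\label{sec:cascade}

The cascade consists of a \emph{base}, which makes moves, followed by \emph{cells} numbered \(h,h+1,\ldots\). Claims for refunds at scale \(k\geq h\) originate in cell \(k^A\), are checked in cell \(k\), and will eventually be paid at cell
\[
r(k)=\max\{h,\lceil k^{2/3}\rceil\}.
\]
They travel along \emph{wire \(k\)}. This wire is either blank or carries a \emph{message} \((u,b,\sigma,\delta)\), where \(0\leq u<\ell_k\), \(b\in\{0,1\}\) and \(\sigma,\delta\in\{0,1\}^N\). The message \emph{announces} \(\sigma\), it is an \emph{opening} if \(u=0\), and its \emph{value} is
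\begin{equation}\label{eq:value}
(-1)^b\,2^u\,Q(\sigma)/(2T_k)=O(1/T_{k-1}).
\end{equation}
A blank wire has value \(0\).

An \emph{input} of cell \(j\) lists the contents of the wires \(k\) with \(r(k)\leq j<k^A\). An input of the base is the content of wire \(h\). Each cell has a \emph{register}. From its register and input it computes an \emph{output}, which is an input for cell \(j-1\) (for the base if \(j=h\)), and then it updates its register. The output copies the relevant wires from the input, except that wire \(k\) is filled by generator \(k\) when \(j=k^A\). The register of cell \(j\) holds verifier \(j\), and also generator \(k\) if \(j=k^A\) with \(k\geq h\). These work as follows.

\medskip\noindent
\textbf{The base} holds \(\tau\in\Z/T_{h-1}\) and a constant \(G\in\Z^N\) with \(\|G\|_\infty\leq C_0T_{h-1}\). It requires that wire \(h\) carries an opening if and only if \(\tau=0\). If an opening announces \(\sigma\), then the base makes the \emph{move} \(G[\sigma]\). In any case it adds \(1\) to \(\tau\).

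\medskip\noindent
\textbf{Verifier \(k\)} holds \(i\in\Z/K_k\), \(u\in\Z/\ell_k\) and \(\sigma,\rho\in\{0,1\}^N\). It reads wires \(k\) and \(k+1\), both of which are in the input of cell \(k\). We say that it \emph{wraps} if \(i=u=0\) and wire \(k\) is not blank. Its update has two stages.
\begin{itemize}
\item[(V1)] Require that wire \(k+1\) carries an opening if and only if the verifier wraps. In that case require \(\rho=0\), and then add to \(\rho\) the parity announced on wire \(k+1\).
\item[(V2)] Suppose wire \(k\) carries \((u',b,\sigma',\delta)\). Require \(u'=u\) and \(b=i_u\). If \(u=0\), add \(\delta\) to \(\sigma\) and add \(\sigma'\) to \(\rho\). Next require \(\sigma=\sigma'\). Finally add \(1\) to \(u\), and also to \(i\) if \(u'=\ell_k-1\).
\end{itemize}

\noindent
\textbf{Generator \(k\)} holds \(\tau\in\Z/T_k\), \(\sigma\in\{0,1\}^N\) and a constant \(G\in\Z^N\) with \(\|G\|_\infty\leq C_0T_k\). Let \(\sigma^+=\sigma+\delta\) if wire \(k+1\) carries an opening with last entry \(\delta\), and let \(\sigma^+=\sigma\) otherwise. Write \(\tau=iT_{k-1}+\tau'\) with \(0\leq\tau'<T_{k-1}\), and put \(u=\lfloor\tau'/P_{k^A}\rfloor\). Using fair splittings into \(K_k\) parts, let \(\sigma'\) be the parity of part \(i\) of \(G[\sigma^+]\), and let \(\sigma''\) be the parity of part \(i-1\pmod{K_k}\) of \(G[\sigma]\). The generator puts \((u,i_u,\sigma',\sigma'+\sigma'')\) on wire \(k\) if \(u<\ell_k\), and otherwise leaves that wire blank. Its update replaces \((\tau,\sigma)\) by \((\tau+P_{k^A},\sigma^+)\).

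\medskip
For a fixed input, each of these updates is a partial injection.

\begin{defn}
In an \emph{ideal evolution}, cell \(j\) acts at those times \(t\geq0\) which are multiples of \(P_j\). Its input is the output of cell \(j+1\) if \(P_{j+1}\) divides \(t\), and is blank otherwise. The base acts on the output of cell \(h\) at every integer time \(t\geq0\). No update fails.
\end{defn}

\begin{lem}\label{lem:ideal}
Let \(Q(\xi)=1\), and choose \(S(I)\) as in Lemma~\ref{lem:plan}. There is an ideal evolution in which the base makes the move \(S(I)\) at the start of each \((h-1)\)-interval \(I\subset[0,\infty)\). Moreover, during child number \(i\) of a \(k\)-interval, say \(I\), wire \(k\) carries exactly \(\ell_k\) messages, of the form \((u,i_u,\overline{S(I)},\cdot)\) for \(u=0,\ldots,\ell_k-1\).
\end{lem}
\begin{proof}
Start the base at \((\tau,G)=(0,G_{h-1})\). Start generator \(k\) with \(\tau=0\), \(G=G_k\) and \(\sigma=\overline{S([-T_k,0))}\). Start verifier \(k\) with \(i=u=0\), \(\rho=0\) and \(\sigma=\overline{S([-T_{k-1},0))}\). If \(I\) begins at time \(t\), let the stated messages be sent at times \(t+uP_{k^A}\). By \eqref{eq:room} these times lie in \(I\) and are multiples of \(P_{k^A}\), so all cells up to \(k^A\) act at these times. Give the opening the last entry \(\overline{S(I)}+\overline{S(I^-)}\), where \(I^-\) is the preceding \((k-1)\)-interval.

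With these messages on wire \(k+1\), the value \(\sigma^+\) in generator \(k\) is always the parity assigned to the current \(k\)-interval. Hence the generator does produce the stated messages on wire \(k\). Verifier \(k\) wraps exactly at the multiples of \(T_k\), which are the times of openings on wire \(k+1\). Its \(\sigma\) tracks the parity of the current child. Its \(\rho\) returns to \(0\) before each wrap, because the vectors assigned to the children of an interval add up to that assigned to the interval. So all requirements are met.
\end{proof}

\section{Running the cascade on four stacks}\label{sec:stacks}

Each cell will be operated by a small device which is itself stored in the preceding cell. For \(j\geq h-1\), the \emph{memory} of \emph{controller \(j\)} consists of
\begin{itemize}
\item a program counter \(\kappa_j\in\Z/2^j\);
\item a \emph{buffer} which can hold an input of cell \(j\) (of the base if \(j=h-1\));
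\item a \emph{hand} of fixed size, with a symbol field, a command field, and some spare bits.
\end{itemize}
The controller has access to four stacks. In one \emph{step} it executes instruction number \(\kappa_j\) of a fixed program and adds \(1\) to \(\kappa_j\). An instruction applies a partial injection to the hand, or exchanges a bit of the hand with a specified bit of the buffer, or executes the command in the command field. The commands are: do nothing; push the symbol field onto stack \(\alpha\), leaving the field zero; require the symbol field to be zero and pop stack \(\alpha\) into it.

The \emph{content} of cell \(j\) is written as three words, its \emph{columns}, each of
\[
L_j=\lceil\ell_j/47\rceil
\]
symbols. Of these \(48L_j\) bits, \(\ell_j\) hold the counter \(i\) of verifier \(j\). Next comes the \emph{header}, which holds the rest of the register together with the memory of controller \(j\). The remaining bits are \emph{workspace}. The header has \(O(j^2)\) bits: an input involves at most \(j^{3/2}\) wires of \(O(\log j)\) bits each, and generator \(k\) has \(O(k^{2A})\) bits. We declare the input of cell \(j\) to be the buffer of controller \(j\) if \(\kappa_j=0\), and to be blank otherwise. The output of the cell is then a function of its header. Operations fail on bit patterns which encode nothing.

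One pass through the program of controller \(j-1\) is called a \emph{turn of cell \(j\)}. It starts with the columns of cell \(j\) on top of stacks \(1,2,3\), and it is to do the following.
\begin{itemize}
\item[(T0)] As its first instruction, require the hand to be zero. Move each column in turn to stack \(4\) and back. Require the workspace to be zero.
\item[(T1)] Add the output of cell \(j\) to the buffer of controller \(j-1\), and require the result to be zero.
\item[(T2)] Update the register of cell \(j\).
\item[(T3)] Perform one step of controller \(j\), whose stacks consist of whatever lies beneath the columns of cell \(j\).
\item[(T4)] Add the output computed from the new content of cell \(j\) to the buffer of controller \(j-1\).
\end{itemize}

\begin{lem}\label{lem:program}
There is \(A\) such that, for all large \(h\), programs exist with these properties for every \(j\geq h\). Whatever the content of cell \(j\), a turn fails precisely when one of the operations in {\rm(T0)--(T4)} fails. Otherwise it performs them, and ends with hand and workspace zero and with the columns back on top of stacks \(1,2,3\). No stack ever holds more than \(L_j\) symbols of cell \(j\), and a stack holds none at a moment when it is pushed or popped on behalf of controller \(j\).
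\end{lem}
\begin{proof}
\emph{Gates.} Controller \(j-1\) can exchange any specified bit of cell \(j\) with a spare bit of its hand. It moves symbols of the relevant column to stack \(4\) until the right one is in its symbol field, makes the exchange, and moves them back. So \(O(L_j)\) instructions suffice to apply a gate to specified bits of the cell, hand and buffer, or to require such a bit to be zero. Only one column is displaced at a time.

\emph{Reduction to small operations.} We express (T1)--(T4) using gates and \emph{small operations}, namely certain partial injections on \(O(j^2)\) bits of the cell. For (T1) and (T4), add the output to a zero part of the workspace, add this to the buffer bit by bit, and add the output again to clear the workspace.

For (T2), first pass through the digits \(i_0,\ldots,i_{\ell_j-1}\) of the large counter. At digit \(u\), add \(1-i_u\) to an integer \(Z\) in the workspace, and also add \(i_u\) to a workspace bit if wire \(j\) carries a message with first entry \(u\). Now \(i=0\) if and only if \(Z=\ell_j\), and the digit needed in (V2) is available. Hence the whole update, apart from the change in \(i\), is a small operation. Then undo the first pass, in decreasing order of \(u\). Just after undoing digit \(u\), the integer \(Z\) counts the zeros among the lower digits; at this moment flip \(i_u\) if \(Z=0\) and wire \(j\) carries a message with first entry \(\ell_j-1\). This adds \(1\) to \(i\) when (V2) calls for it.

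For (T3), a small operation finds the command which controller \(j\) is about to execute (``do nothing'' if its instruction is of another kind). Copy this command into spare bits of the hand of controller \(j-1\), and exchange further spare bits with the symbol field of controller \(j\). For \(\alpha=1,\ldots,4\) in turn, move column \(\alpha\) to stack \(4\) if \(\alpha\leq3\), execute the copied command on the borrowed symbol field if it concerns stack \(\alpha\), and move the column back. Return the symbol field, and erase the copied command by computing it again. A last small operation executes the instruction if it is of another kind, and advances \(\kappa_j\). The assertions about stacks are clear from this description.

\emph{Circuits.} Suppose that a Turing machine \(\TA\) evaluates each small operation \(f\), its inverse, and membership of its domain, within \(j^c\) steps. The input of \(\TA\) includes \(h\), \(j\), the name of \(f\) and any loop index; these are written into the workspace, and later erased, by \textsc{not} gates. Using (F1) we can require \(z\) to be in the domain, and then perform
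\[
(z,0)\mapsto(z,f(z))\mapsto(0,f(z))\mapsto(f(z),0).
\]
This yields a program for controller \(j-1\), of length polynomial in \(j\) and using \(O(j^{2c})\) bits of workspace. Pad each loop body with identity instructions to a fixed length, and pad the whole program to length \(2^{j-1}\). The instruction with a given number can then be found by a bounded number of arithmetic operations on \(O(j)\)-bit integers, followed by reference to the description of \(\TA\) and the layout of the header. In particular it is found \emph{without running} \(\TA\).

\emph{Self-reference.} It remains to find \(\TA\); the circularity is that the small operations for cell \(j\) refer to the program of controller \(j\). Let \(\TB\) be a Turing machine which is given a description of an arbitrary \(\TA\) and integers \(A,c\), and which evaluates the small operations for cell \(j\), their inverses and their domains, using for controller \(j\) the program just assembled from \(\TA,A,c\). (If that program does not fit, the answer of \(\TB\) is immaterial.) This needs only the look-up of one instruction and elementary arithmetic on \(O(j^2)\) bits. So \(\TB\) runs in time \(Cj^{c_0}\), where \(c_0\geq2\) is an absolute constant, and \(C\) depends on \(\TA,A,c,N,C_0\) but not on \(h\leq j\). Set \(c=c_0+1\) and \(A=c+1\), and obtain \(\TA\) from (F2). If \(h\) is large then, for all \(j\geq h\), this \(\TA\) halts within \(j^c\) steps and the programs fit into \(2^{j-1}\) instructions. Header and workspace also fit, since they need \(O(j^{2c})\) bits whereas \(48L_j-\ell_j\geq\ell_j/47\) has order \(j^{2c+1}\).
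\end{proof}

Let \(\Mach\) be the machine whose state comprises the memory of controller \(h-1\) and the data \((\tau,G)\) of the base. In a transition, the base first acts on the buffer if \(\kappa_{h-1}=0\), and then the controller makes one step. This is a reversible stack machine in the sense of Definition~\ref{def:machine}: the counter identifies the last instruction, commands leave the command field unchanged, and all other operations are partial injections. A turn of cell \(j\) takes \(pP_j\) transitions of \(\Mach\), so we count \(p\) transitions as one unit of time. Let \(S(e)\) be the move made by the base in transition \(e\), or \(0\) if there is none.

\begin{lem}\label{lem:run}
Every ideal evolution is reproduced by an infinite run of \(\Mach\).
\end{lem}
\begin{proof}
Place the columns of cells \(h,h+1,\ldots\) in order on stacks \(1,2,3\), and fill stack \(4\) with zeros. Set registers and buffers to the registers and inputs of the evolution at time \(0\). Set program counters, hands and workspaces to zero. Fix \(R\). We show by downward induction on \(j\leq R\) that controller \(j\) can make all its steps before time \(P_R\), with its buffer holding the ideal input whenever \(\kappa_j=0\). For \(j=R\) there is only one step, which checks that the hand is zero. If the assertion holds for \(j\), then by Lemma~\ref{lem:program} the turns of cell \(j\) before time \(P_R\) succeed and follow the evolution; here (T4) in each turn prepares the buffer for (T1) in the next. This is the assertion for \(j-1\). Finally let \(R\to\infty\).
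\end{proof}

\section{Tolls, and runs with errors}\label{sec:errors}

Let \(\lambda=2^{-18}\). For a symbol \(a\) put \(\phi_a(y)=\lambda(y+4a+1)\), and for a word \(w=a_1\cdots a_r\) put \(\phi_w=\phi_{a_1}\circ\cdots\circ\phi_{a_r}\). Each of the intervals
\[
[0,1]\subset[-1,2]\subset J=[-\tfrac54,\tfrac94]\subset J'=(-\tfrac32,\tfrac52)
\]
is mapped into itself by every \(\phi_a\), with disjoint images for distinct \(a\).

Let \(X=[-1,2]^{n-1}\), with the coordinate \(x^\alpha\) representing stack \(\alpha\) for \(\alpha\leq4\). To each transition \(e\) attach a box \(X_e\subset X\) and an affine map \(f_e\). If \(e\) leaves the stacks alone, then \(X_e=X\) and \(f_e\) is the identity. If \(e\) pushes \(a\) onto stack \(\alpha\), then \(X_e=X\) and \(f_e\) applies \(\phi_a\) to \(x^\alpha\). If \(e\) pops \(a\) from stack \(\alpha\), then \(X_e=\{x\in X:x^\alpha\in\phi_a[-1,2]\}\) and \(f_e\) applies \(\phi_a^{-1}\) to \(x^\alpha\). By Definition~\ref{def:machine}, the boxes \(X_e\) are disjoint for transitions leaving a given state, and the boxes \(f_e(X_e)\subset X\) are disjoint for transitions entering a given state.

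\begin{defn}
A \emph{pseudo-run} is a finite sequence of consecutive transitions \(e_t\) of \(\Mach\), together with points \(x_t\in X_{e_t}\). Its \emph{errors} are \(\eps_t=\|x_{t+1}-f_{e_t}(x_t)\|_\infty\).
\end{defn}

Put \(D_k=L_h+\cdots+L_k\). Since \(18/47<0.39\), for large \(h\) and all \(k\geq h\) we have, using \eqref{eq:small},
\begin{equation}\label{eq:depth}
\lambda^{-D_k}\leq T_k^{0.39}\qquad\text{and}\qquad 2pP_k\,T_k^{-2/5}\leq\tfrac14\lambda^{D_k}.
\end{equation}

Refunds are paid by reading the coordinates. Given three words \(w=(w_1,w_2,w_3)\) of length \(D_{r(k)}\), interpret them as the columns of cells \(h,\ldots,r(k)\). If the program counters in all these cells are zero, let \(v_k(w)\) be the value \eqref{eq:value} of wire \(k\) in the buffer of controller \(r(k)\). Otherwise, or if that wire is not validly encoded, let \(v_k(w)=0\). Choose a smooth \(\chi:\R\to[0,1]\), equal to \(1\) on \(J\) and supported in \(J'\). If \(e\) leaves a state with \(\kappa_{h-1}=0\), put
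\[
F_k(e,x)=\sum_w v_k(w)\prod_{\alpha=1}^3\chi\bigl(\phi_{w_\alpha}^{-1}(x^\alpha)\bigr),
\]
and for other \(e\) put \(F_k(e,x)=0\). The \emph{toll} is
\begin{equation}\label{eq:toll}
W(e,x)=\frac1{2p}+\frac{Q(S(e))}{2T_{h-1}}-\sum_{k\geq h}F_k(e,x).
\end{equation}

\begin{lem}\label{lem:smooth}
For large \(h\), each \(W(e,\cdot)\) is a \(C^\infty\) function bounded below by \(w_0=1/(4p)\).
\end{lem}
\begin{proof}
The summands of \(F_k\) have disjoint supports. So \eqref{eq:value} and \eqref{eq:depth} give \(\|F_k\|_{C^m}\leq C_mT_{r(k)}^m/T_{k-1}\). This is summable for every \(m\), since \(r(k)=o(k)\). For \(m=0\) the sum is \(O(1/T_{h-1})\), which is less than \(1/(4p)\) when \(h\) is large.
\end{proof}

From now on \(h\) is fixed. In a pseudo-run, match the pushes and pops of each stack on the last-in, first-out principle. A pop need not return the symbol of its matching push, but it does so when the errors are small.

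\begin{lem}\label{lem:read}
Suppose that a symbol is pushed onto stack \(\alpha\) at step \(t_0\), and that before step \(t_1>t_0\) it is not popped and never has more than \(D-1\) symbols above it. Suppose that \(\sum_{t_0\leq t<t_1}\eps_t\leq\lambda^D/4\). Let \(w\) be the word of symbols pushed onto this stack from step \(t_0\) onwards and not popped before step \(t_1\), topmost first. Then \(x_{t_1}^\alpha\in\phi_w(J)\). If step \(t_1\) pops this stack, then it returns the first letter of \(w\).
\end{lem}
\begin{proof}
The second conclusion follows from the first, as the sets \(\phi_a(J)\) are disjoint. We prove by induction on \(t_1\) that \(\phi_w^{-1}(x^\alpha_{t_1})\) is within \(\lambda^{-D}\sum\eps_t\leq\frac14\) of \(x^\alpha_{t_0}\in[-1,2]\). Indeed a push, or a pop which returns the correct symbol, leaves \(\phi_w^{-1}(x^\alpha)\) unchanged, while an error \(\eps_t\) changes it by at most \(\lambda^{-D}\eps_t\).
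\end{proof}

Call \(t\) a \emph{\(k\)-shock} if \(\eps_t>T_k^{-2/5}\). Every \((k-1)\)-shock is a \(k\)-shock. The number \(n_k\) of \(k\)-shocks satisfies
\begin{equation}\label{eq:shocks}
n_k\leq T_k^{4/5}\sum_t\eps_t^2 .
\end{equation}

We define \emph{\(k\)-cores} recursively, simultaneously with the proof of the next lemma. The whole pseudo-run is the only \((h-1)\)-core, and it consists of steps of controller \(h-1\). Suppose that each \((k-1)\)-core consists of consecutive steps of controller \(k-1\). Cut these cores into pieces at the \(k\)-shocks. In each piece, group the steps into turns of cell \(k\), beginning whenever \(\kappa_{k-1}=0\). Discard the incomplete turns at the two ends, and also the first complete turn. What remains, if anything, is a \(k\)-core.

\begin{lem}\label{lem:core}
For every \(k\geq h\):
\begin{enumerate}
\item within a \(k\)-core, each turn of cell \(k\) performs {\rm(T0)--(T4)} correctly on the content left by the previous turn, and all its requirements hold (although a pop made for controller \(k\) may return any symbol);
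\item there are at most \(1+n_k\) \(k\)-cores, and at most \(6pP_k(1+n_k)\) transitions lie outside them;
\item for \(t\) in a \(k\)-core, \(F_k(e_t,x_t)\) is the value of wire \(k\) in the input of cell \(k\) if a turn of that cell begins at \(t\), and is \(0\) otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
1. By induction and Lemma~\ref{lem:program}, pushes and pops of controller \(k-1\) are pushes and pops of \(\Mach\), made when the stack in question holds no symbols of cells \(h,\ldots,k-1\). Consider one piece. In its first complete turn, take the content of cell \(k\) to be whatever is popped in (T0). From then on, each symbol pushed as part of cell \(k\) is popped in the same turn or in (T0) of the next, hence within \(2pP_k\) transitions, and meanwhile has fewer than \(D_k\) symbols above it. There is no \(k\)-shock inside the piece, so by \eqref{eq:depth} and Lemma~\ref{lem:read} the symbol is returned intact. Thus Lemma~\ref{lem:program} applies to every complete turn. None of these turns fails, since the steps of controller \(k-1\) do not. Each contains one step of controller \(k\), as the recursion needs.

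2. Distinct pieces are separated by \(k\)-shocks, and at most three turns are discarded from each. So the number of transitions outside \(k\)-cores is at most \(\sum_{j\leq k}3pP_j(1+n_j)\).

3. If \(\kappa_{h-1}\neq0\) at step \(t\), there is nothing to prove. Otherwise let \(j\leq r(k)\) be maximal such that a turn of cell \(j\) begins at \(t\). The top \(D_j\) symbols of stacks \(1,2,3\) are then the columns of cells \(h,\ldots,j\), and they were pushed during the previous turn of cell \(j\). By Lemma~\ref{lem:read}, only triples \(w\) which begin with these columns contribute to \(F_k(e_t,x_t)\). If \(j<r(k)\) then \(\kappa_j\neq0\), so \(F_k(e_t,x_t)=0\), and no turn of cell \(k\) begins. If \(j=r(k)\), then \(F_k(e_t,x_t)\) is exactly the value of wire \(k\) in the input of cell \(r(k)\). For \(r(k)\leq j'<k\), requirement (T1) shows that wire \(k\) in the input of cell \(j'\) agrees with that in the input of cell \(j'+1\) if a turn of cell \(j'+1\) begins at \(t\); otherwise it is blank. The assertion follows.
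\end{proof}

An \emph{\((h-1)\)-wrap} is a transition at which the base acts with \(\tau=0\). For \(k\geq h\), a \emph{\(k\)-wrap} is the beginning of a turn of cell \(k\), within a \(k\)-core, in which verifier \(k\) wraps. A \emph{\(k\)-block} \(B\) is the stretch from one \(k\)-wrap up to, but excluding, the next \(k\)-wrap in the same core. Write \(S(B)=\sum_{t\in B}S(e_t)\) and \(E(B)=E(S(B),T_k)\).

\begin{lem}\label{lem:block}
At the start of a \(k\)-block \(B\), wire \(k+1\) announces \(\overline{S(B)}\) to cell \(k\) (to the base if \(k=h-1\)). If \(k\geq h\), then \(B\) is a union of \(K_k\) consecutive \((k-1)\)-blocks \(B_i\), and
\begin{equation}\label{eq:block}
\sum_{t\in B}F_k(e_t,x_t)\leq\sum_iE(B_i)-E(B).
\end{equation}
\end{lem}
\begin{proof}
For \(k=h-1\), the block contains one move, which has the announced parity. Let \(k\geq h\). By (V2), cell \(k\) receives exactly one message on wire \(k\) during \(B\) for each pair \((i,u)\). This message has the form \((u,i_u,\sigma_i,\cdot)\), with \(\sigma_i\) independent of \(u\). By (T1), cell \(k-1\) (or the base) receives the same messages at the same moments, and no others on this wire. Its own requirements force the openings among them to coincide with the \((k-1)\)-wraps. The same applies to the opening at the \(k\)-wrap which terminates \(B\). Therefore \(B\) consists of \(K_k\) consecutive \((k-1)\)-blocks \(B_i\), and \(\sigma_i=\overline{S(B_i)}\) by induction. Lemmas~\ref{lem:core}(3) and~\ref{lem:refund} now give \eqref{eq:block}. Finally (V1) requires \(\rho=0\) at both wraps. In between, \(\rho\) has received the parity announced on wire \(k+1\), together with \(\sum_i\sigma_i=\overline{S(B)}\). So these two agree.
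\end{proof}

\begin{thm}[Savings are controlled by squared errors]\label{thm:lower}
There is a constant \(C_1\) such that every pseudo-run satisfies
\[
\sum_tW(e_t,x_t)\;\geq\;\Bigl|\sum_t\pi S(e_t)\Bigr|-C_1\Bigl(1+\sum_t\eps_t^2\Bigr).
\]
\end{thm}
\begin{proof}
First consider refunds paid outside blocks. In each \(k\)-core, at most \(2K_k\ell_k\) messages on wire \(k\) fall outside \(k\)-blocks. By Lemma~\ref{lem:core}, \eqref{eq:value} and \eqref{eq:small}, the sum of \(|F_k(e_t,x_t)|\) over all \(t\) outside \(k\)-blocks is at most
\[
\frac{C}{T_{k-1}}\,(2K_k\ell_k+6pP_k)(1+n_k)\leq C'\,T_k^{-9/10}(1+n_k).
\]
By \eqref{eq:shocks}, the sum of these bounds over \(k\) is \(O(1+\sum\eps_t^2)\).

The first two terms of \eqref{eq:toll} contribute at least the sum of \(E(B)\) over all \((h-1)\)-blocks. Subtract the refunds paid inside blocks, using \eqref{eq:block}. There are finitely many blocks, and the sum telescopes to \(\sum E(B)\) taken over the blocks which are maximal under inclusion. By Lemma~\ref{lem:energy} this is at least \(|\sum\pi S(B)|\). The maximal blocks are disjoint and contain every move of the pseudo-run except the last, which is bounded.
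\end{proof}

\begin{thm}[The Euclidean price is attained]\label{thm:upper}
For every unit vector \(v\in V\) and every \(R\geq h\) there is a pseudo-run without errors, with all points in \([0,1]^{n-1}\), such that
\[
\sum_t\pi S(e_t)=T_Rv+O(1),\qquad\sum_tW(e_t,x_t)=T_R+O(1)\qquad(R\to\infty).
\]
It is an initial segment of an infinite sequence with the same first two properties.
\end{thm}
\begin{proof}
Write \(v=\pi\xi\) with \(Q(\xi)=1\), and take the run supplied by Lemmas~\ref{lem:ideal} and~\ref{lem:run}. Represent a stack \(a_1a_2\cdots\) by \(\lim_r\phi_{a_1\cdots a_r}(0)\in[0,1]\), and set any further coordinates to \(0\). There are no errors, and \(F_k\) reads the true columns, so it pays precisely the values of the messages on wire \(k\). Stop at time \(T_R\). The total move is \(S=S([0,T_R))=T_R\xi+O(1)\). All splittings are fair, so by Lemma~\ref{lem:refund} the refunds with \(k\leq R\) reduce the total toll to exactly \(E(S,T_R)=T_R+O(1)\). For \(k>R\), at most \(\ell_k\) messages have been sent on wire \(k\). Their values add up to \(O(\sum_k\ell_k/T_{k-1})=O(1)\).
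\end{proof}

\section{Riemannian metrics}\label{sec:metric}

For each state of \(\Mach\) take a \emph{slab} \(X\times[-\frac14,\frac14]\), and for each transition \(e\) take a \emph{tube} \(X_e\times[\frac14,\frac34]\), with coordinates \((x,s)\). Attach the bottom of the tube to the top of the slab of its initial state by inclusion. Attach its top to the bottom of the slab of its final state by \(f_e\). The attaching regions are disjoint, so the result \(\Net\) is a compact thickening of the transition graph. The \emph{height} \(s\) is defined modulo \(1\) on \(\Net\), and we lift it to a real function along any path.

We embed \(\Net\) in \(M\) as follows. Place the slabs, preserving orientation, as small disjoint boxes in a coordinate ball. Join the centres of the two attaching regions of \(e\) by an arc which, when closed up inside the ball, represents \(\pi S(e)\in\Gamma\). By general position, the arcs can be taken embedded, disjoint, and meeting the slabs only transversally at their ends. Thicken them to tubes, which become thin away from their ends. The prescribed coordinates can be matched at both ends because \(M\) is oriented, each \(f_e\) preserves orientation, and \(GL^+(n-1,\R)\) is connected. For some constant \(C_2\), the displacement of any path in \(\Net\) is then within \(C_2\) of the signed sum of the classes \(\pi S(e)\) of the tubes which it crosses.

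Choose a smooth non-decreasing \(\psi\) with \(\psi=0\) on \([0,\frac13]\) and \(\psi=1\) on \([\frac23,1]\). For \(\mu>0\) define a smooth metric \(g_\mu=\omega^2ds^2+\mu^2g_\perp\) on \(\Net\). On slabs, \(\omega=w_0\) and \(g_\perp=|dx|^2\). On the tube of \(e\),
\[
\omega=w_0+\psi'(s)\bigl(W(e,x)-w_0\bigr),\qquad g_\perp=(1-\psi(s))\,|dx|^2+\psi(s)\,|d(f_ex)|^2 .
\]
By Lemma~\ref{lem:smooth}, \(\omega\) is smooth and at least \(w_0\). The path through the tube of \(e\) with \(x\) constant, from height \(0\) to height \(1\), has length exactly \(W(e,x)\).

\begin{lem}\label{lem:tubes}
For large \(\mu\) there is \(C\) such that every path \(\gamma\) in \(\Net\) satisfies \(\len_{g_\mu}(\gamma)\geq|\Delta(\gamma)|-C\).
\end{lem}
\begin{proof}
The point is that \(\gamma\) need not traverse the tubes in a consistent direction. Put \(C_3=C_1+C_2\), and fix an integer \(H\) with \(2Hw_0\geq C_2+C_3\). Call the \(g_\perp\)-length of a path its \emph{drift}.

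Consider a path whose height varies by at most \(3H\). So long as it has entered at most one tube between any two consecutive integer heights, the slabs and tubes visited form a chain. The affine maps \(f_e\) then extend the coordinate \(x\) of any slab of the chain over the whole chain, and this coordinate changes by at most \(C_H\) times the drift, where \(C_H\) does not depend on \(\mu\). Distinct attaching regions on one face of a slab are at least \(\lambda\) apart. So there is \(\theta\in(0,1]\), independent of \(\mu\), such that a path of this kind with drift at most \(2\theta\) stays in a single chain. After increasing \(C_H\), its displacement is at most \(C_H\).

Cut \(\gamma\) when its height first lies in \(H\Z\), and thereafter whenever it reaches an element of \(H\Z\) different from the one at the previous cut. This produces finitely many \emph{legs}, each going up or down by \(H\), and at most two end pieces. On each of these the height varies by at most \(2H\). Call such a part \emph{rough} if its drift \(d\) exceeds \(\theta\), and \emph{gentle} otherwise. Subdivision shows that a rough part has \(|\Delta|\leq2C_Hd/\theta\), while its length is at least \(\mu d\). So for large \(\mu\) it satisfies
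\begin{equation}\label{eq:surplus}
\len\geq|\Delta|+C_3 .
\end{equation}
A pair of consecutive gentle legs with opposite directions stays in one chain and returns to its starting height. It has \(|\Delta|\leq C_2\) and length at least \(2Hw_0\), so it too satisfies \eqref{eq:surplus}. An end piece always satisfies \(\len\geq|\Delta|-C_H\).

Remove the end pieces, the rough legs, and a maximal disjoint family of such pairs. What is left consists of strings of gentle legs, each string having a single direction. The number of strings is at most one more than the number of rough legs and pairs removed. It is therefore enough to show that each string satisfies \(\len\geq|\Delta|-C_3\).

Reversing the string if necessary, suppose that it goes up. Divide each leg into \(H\) consecutive arcs, each running from an integer height to the next. Arc \(t\) crosses the unique tube \(e_t\) of its chain between these heights, and the \(e_t\) are consecutive transitions. Let \(d_t\leq1\) be the drift of the arc. Let \(x_t\in X_{e_t}\) minimize \(W(e_t,\cdot)\) along a crossing of that tube, and write \(W_t=W(e_t,x_t)\). Then \(\int\omega\,|ds|\geq W_t\) over the arc. By Minkowski's inequality the length of the arc is at least
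\[
\sqrt{W_t^2+\mu^2d_t^2}\;\geq\;W_t+\tfrac12\mu d_t^2,
\]
provided that \(\mu\geq2\max W\). Comparing \(f_{e_t}(x_t)\) and \(x_{t+1}\) with the coordinate of the common endpoint of the two arcs shows that \((e_t,x_t)\) is a pseudo-run with \(\eps_t\leq C_H(d_t+d_{t+1})\). By Theorem~\ref{thm:lower}, the length of the string is at least
\[
|\Delta|-C_2-C_1+\bigl(\tfrac12\mu-4C_1C_H^2\bigr)\sum_td_t^2 .
\]
This suffices once \(\mu\geq8C_1C_H^2\).
\end{proof}

\begin{thm}\label{thm:main}
Let \(M\) be a closed connected orientable smooth manifold of dimension \(n\geq5\). Every Euclidean norm on \(H_1(M;\R)\) is the stable norm of a \(C^\infty\) Riemannian metric \(g\) on \(M\). Moreover there is a compact set \(\Net_0\neq M\) such that every smooth metric \(g'\geq g\) which agrees with \(g\) on \(\Net_0\) has the same stable norm.
\end{thm}
\begin{proof}
We may suppose \(V\neq0\). Let \(\Net_0\) be the union of the paths with \(x\) constant from height \(0\) to height \(1\) through the tube of \(e\), taken over all \(e\) and all \(x\in X_e\) such that both \(x\) and \(f_e(x)\) lie in \([0,1]^{n-1}\). This is a compact subset of the interior of \(\Net\). Choose open sets with \(\Net_0\subset U_1\Subset U_2\Subset\operatorname{int}\Net\). Choose smooth functions \(\chi_1,\chi_2:M\to[0,1]\), with \(\chi_1=1\) on \(\Net_0\) and supported in \(U_1\), and with \(\chi_2=1\) on \(U_2\) and supported in \(\operatorname{int}\Net\). Let \(g_0\) be a metric on \(M\) for which every path has length at least \(|\Delta|\), and let \(d_0>0\) be the \(g_0\)-distance from \(U_1\) to \(M\setminus U_2\). With \(\mu\) and \(C\) as in Lemma~\ref{lem:tubes}, put
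\[
g=\chi_2\,g_\mu+\Lambda^2(1-\chi_1)\,g_0,\qquad\Lambda=1+C/d_0 .
\]

Let \(\gamma\) be any path in \(M\). For each maximal time interval which it spends in \(U_2\) and during which it meets \(\overline{U_1}\), call the stretch from its first to its last point in \(\overline{U_1}\) a \emph{visit}. There are finitely many visits, and each has \(g\)-length at least \(|\Delta|-C\) by Lemma~\ref{lem:tubes}. Outside the visits \(g\geq\Lambda^2g_0\). A stretch between consecutive visits has \(g_0\)-length at least \(d_0\), hence \(g\)-length at least \(|\Delta|+(\Lambda-1)d_0=|\Delta|+C\). Summing, \(\len_g(\gamma)\geq|\Delta(\gamma)|-C\). Applying this to iterates of closed curves gives \(\|\cdot\|_g\geq|\cdot|\).

Conversely, let \(v\) be a unit vector. Theorem~\ref{thm:upper} provides paths in \(\Net_0\), where \(g=g_\mu\), of length \(T_R+O(1)\) and displacement \(T_Rv+O(1)\). Close them up by paths of bounded length and let \(R\to\infty\), to obtain \(\|v\|_g\leq1\). Both bounds persist for any metric \(g'\) as in the statement.
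\end{proof}

\begin{cor}\label{cor:tori}
For \(n\geq5\), every flat metric on the \(n\)-torus has the same stable norm as some non-flat \(C^\infty\) metric. The latter can be taken to have arbitrarily large volume.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:main} to the stable norm of the flat metric. Then enlarge \(g\) within a ball disjoint from \(\Net_0\), so that on a smaller ball it is a large multiple of a round metric.
\end{proof}

\begin{rem}
Mather's \(\beta\)-function for a geodesic flow is half the square of the stable norm, so for these tori it is a positive definite quadratic form. Nevertheless they have conjugate points, by the theorem of Burago and Ivanov (1994). This contrasts with the two-torus, where differentiability of \(\beta\) already implies a form of integrability (Massart and Sorrentino, 2011).
\end{rem}

\section{Conclusion}\label{sec:conclusion}

The following have been proved above.
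\begin{enumerate}
\item A finite reversible machine with four stacks and smooth tolls can charge exactly a prescribed Euclidean norm, in a way which is stable against errors measured by the sum of their squares.
\item Every Euclidean norm is the stable norm of a smooth metric on any closed connected orientable manifold of dimension at least five, irrespective of the first Betti number.
\item In dimensions \(n\geq5\), no flat torus is determined among smooth Riemannian tori by its stable norm. So in these dimensions, and in degree one, the closeness hypothesis of Marques, Neves and Sun (2026) cannot be removed.
\end{enumerate}

We have not decided the question for tori of dimension three or four. The restriction enters through \eqref{eq:depth} and \eqref{eq:shocks}. A clock with \(T\) states, divided among three columns, survives errors of size \(T^{-2/5}\), and it matters that \(2/5<1/2\). In dimension four the same scheme would leave only two columns, and the exponent would be slightly greater than \(1/2\). A different idea seems to be needed there.

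The stable norm is an asymptotic quantity, and we do not claim that every integral class contains a closed geodesic of exactly its Euclidean length. The results therefore do not settle whether flat tori are determined by their marked length spectrum. Finally, both the tubes and the refunds rely on cut-off functions, so the construction says nothing about real-analytic metrics.

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt\parsep=0pt}
\item Babenko, I. and F. Balacheff (2006). Sur la forme de la boule unit\'e de la norme stable unidimensionnelle. \emph{Manuscripta Math.} 119, 347--358.
\item Bangert, V. (1990). Minimal geodesics. \emph{Ergodic Theory Dynam. Systems} 10, 263--286.
\item Bangert, V. (1994). Geodesic rays, Busemann functions and monotone twist maps. \emph{Calc. Var. Partial Differential Equations} 2, 49--63.
\item Bennett, C. H. (1973). Logical reversibility of computation. \emph{IBM J. Res. Develop.} 17, 525--532.
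\item Burago, D. (1992). Periodic metrics. \emph{Adv. Soviet Math.} 9, 205--210.
\item Burago, D. and S. Ivanov (1994). Riemannian tori without conjugate points are flat. \emph{Geom. Funct. Anal.} 4, 259--269.
\item Burago, D. and S. Ivanov (1995). On asymptotic volume of tori. \emph{Geom. Funct. Anal.} 5, 800--808.
\item Burago, D. and S. Ivanov (2015). Uniform approximation of metrics by graphs. \emph{Proc. Amer. Math. Soc.} 143; arXiv:1210.2435.
\item Burago, D., S. Ivanov and B. Kleiner (1997). On the structure of the stable norm of periodic metrics. \emph{Math. Res. Lett.} 4, 791--808.
\item Cardona, R., E. Miranda, D. Peralta-Salas and F. Presas (2021). Constructing Turing complete Euler flows in dimension 3. \emph{Proc. Natl. Acad. Sci. USA} 118; arXiv:2012.12828.
\item Durand, B., A. Romashchenko and A. Shen (2012). Fixed-point tile sets and their applications. \emph{J. Comput. System Sci.} 78, 731--764.
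\item Federer, H. (1974). Real flat chains, cochains and variational problems. \emph{Indiana Univ. Math. J.} 24, 351--407.
\item G\'acs, P. (1986). Reliable computation with cellular automata. \emph{J. Comput. System Sci.} 32, 15--78.
\item Hedlund, G. A. (1932). Geodesics on a two-dimensional Riemannian manifold with periodic coefficients. \emph{Ann. of Math.} 33, 719--739.
\item Marques, F. C., A. Neves and A. Sun (2026). Rigidity and non-rigidity of the stable norm on \(T^n\). arXiv:2608.15376.
\item Massart, D. and A. Sorrentino (2011). Differentiability of Mather's average action and integrability on closed surfaces. \emph{Nonlinearity} 24; arXiv:0907.2055.
\item Moore, C. (1991). Generalized shifts: unpredictability and undecidability in dynamical systems. \emph{Nonlinearity} 4, 199--230.
\item Nguyen, H. (2026). Minimal foliations, codimension-one stable norms, and a question of Bangert. arXiv:2608.18428.
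\item Seiferas, J. and P. M. B. Vit\'anyi (1988). Counting is easy. \emph{J. Assoc. Comput. Mach.} 35, 985--1000.
\item Sipser, M. (2013). \emph{Introduction to the Theory of Computation} (third edition). Cengage Learning.
\end{list}

\end{document}
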